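\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathrm C}
\newcommand{\M}{\mathrm M}
\newcommand{\K}{\mathrm K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tsr}{\mathrm{tsr}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Stable rank of non-minimal transformation group C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

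\begin{abstract}
Let a countably infinite amenable group $\Gamma$ act with the marker property on a compact metrizable space $X$. It is shown that the stable rank of $\C(X)\rtimes\Gamma$ is at most $\lfloor\frac12\mdim(X,\Gamma)\rfloor+2$. Neither minimality nor comparison is assumed. The bound is optimal, except possibly when the mean dimension is a positive even integer.

Moreover, the stable rank is determined for every free action on a finite-dimensional space. It is one if all quotients by invariant open sets are finite and have zero index map, and it is two otherwise.
\end{abstract}

\maketitle

\section{Introduction}

The stable rank $\tsr(A)$ of a unital C*-algebra $A$, introduced by Rieffel \cite{Rie83}, is the least $k$ for which the left invertible columns are dense in $A^k$. It is a noncommutative dimension: $\tsr(\C(X))=\lfloor\frac12\dim X\rfloor+1$.

For a crossed product $\C(X)\rtimes\Gamma$, most of the literature concerns minimal actions. Stable rank one was obtained by Suzuki \cite{Suz} for minimal almost finite groupoids, and by Alboiu and Lutley \cite{AL} for minimal homeomorphisms of infinite spaces. Li and Niu \cite{LN} proved it for free minimal actions of amenable groups with the uniform Rokhlin property (URP) and Cuntz comparison of open sets (COS). Their method was extended to certain actions of free groups in \cite{BGK}. Recently, Glasner and Liu \cite{GL} showed that dynamical comparison is automatic for actions of amenable groups on zero-dimensional spaces (see also \cite{ET}).

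Without minimality, stable rank one can fail even for a free $\mathbb Z$-action on the Cantor set. For $\mathbb Z$-actions this was studied by Poon \cite{Poon} and by Bezuglyi, Niu and Sun \cite{BNS}, and actions on the circle are treated in \cite{Bell}.

In this paper we remove minimality, the (URP) and the (COS) from the setting of \cite{LN}, and we keep only the marker property (Definition \ref{marker}). This property follows from the (URP). It also holds for all extensions of free minimal systems, and for all free actions on finite-dimensional spaces. Throughout, $\Gamma$ is a countably infinite amenable group and $X$ is a compact metrizable space.

\begin{thmA}[Theorems \ref{upper} and \ref{sharp}]
If $(X,\Gamma)$ has the marker property, then
$$\tsr(\C(X)\rtimes\Gamma)\leq\Big\lfloor\frac{\mdim(X,\Gamma)}{2}\Big\rfloor+2 .$$
For every $\Gamma$ and every real $m\geq0$ which is not a positive even integer, there is a free action with the marker property, mean dimension at most $m$, and stable rank $\lfloor m/2\rfloor+2$.
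\end{thmA}

Thus mean dimension, which does not affect the stable rank in \cite{LN}, becomes relevant once minimality is dropped. The estimate is a counterpart of Niu's bound for the radius of comparison \cite{Niu}. We prove it with $\mdim$ replaced by an invariant $\mdim_*\leq\mdim$ which vanishes on free minimal systems.

For a free action on a finite-dimensional space, Theorem A leaves two possible values. The second result decides between them.

\begin{thmB}[Theorem \ref{criterion}]
Let $\Gamma$ act freely on $X$, where $\dim X<\infty$. Then $\tsr(\C(X)\rtimes\Gamma)=1$ if, and only if, for every non-empty closed invariant set $Y\subseteq X$, the algebra $\C(Y)\rtimes\Gamma$ is finite and the map
$$\K_1(\C(X)\rtimes\Gamma)\to\K_1(\C(Y)\rtimes\Gamma)$$
is surjective. In all other cases the stable rank is $2$.
\end{thmB}

The proofs also give the following:
\begin{itemize}
\item For a free action on a finite-dimensional space, $A=\C(X)\rtimes\Gamma$ satisfies $\GL(A)/\GL_0(A)\cong\K_1(A)$ (Corollary \ref{K1}).
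\item If $X_0$ is free and minimal and $Y$ is any system, then $\tsr(\C(X_0\times Y)\rtimes\Gamma)\leq\lfloor\frac12\mdim(Y,\Gamma)\rfloor+2$, whatever the mean dimension of $X_0$.
\item The stable rank theorem of \cite{LN} is recovered, without the (URP) or the (COS) (Section \ref{remarks}).
\end{itemize}

As in \cite{RorUHF} and \cite{LN}, the basic step is to approximate a two-sided zero divisor by invertible elements. We do this in Section \ref{zero} by changing the element a small piece at a time. The pieces are obtained from a sumset lemma of Petridis \cite{Pet}, and no F{\o}lner towers are used.

The comparison needed to move these pieces is proved in Section \ref{comparison}. The idea of deriving comparison from a three-to-two principle is due to Glasner and Liu \cite{GL}; here it has to be carried out in arbitrary dimension, with an error bounded by an absolute constant. The passage from that principle to an almost lossless halving is modelled on the reduction of degree splitting to sinkless orientation in \cite{GHK}.

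\section{Notation and preliminaries}

\subsection{Markers and mean dimension}
Actions are on the left. A finite set $F\subseteq\Gamma$ is $(K,\delta)$-invariant if $\abs{KF\triangle F}<\delta\abs F$, and limits over $F$ are taken as $F$ becomes more and more invariant. An open set $O\subseteq X$ is \emph{full} if $\Gamma O=X$. By compactness, a full open set contains a compact set with full interior.

\begin{defn}[cf.~\cite{Sza}]\label{marker}
An \emph{$F$-marker} is a full open set $O$ such that the sets $g\overline O$, $g\in F$, are pairwise disjoint. The system has the \emph{marker property} if it has an $F$-marker for every finite $F\subseteq\Gamma$.
\end{defn}

For a finite open cover $\mathcal U$, let $\mathcal D(\mathcal U)$ be the least dimension of the nerve of a finite open refinement, and put $\mathcal U_F=\bigvee_{g\in F}g^{-1}\mathcal U$. The mean dimension \cite{LW} is $\mdim(X,\Gamma)=\sup_{\mathcal U}\lim_F\mathcal D(\mathcal U_F)/\abs F$. For a system with the marker property, define
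$$\mdim_*(X,\Gamma)=\sup_{\mathcal U}\,\liminf_F\,\inf\Big\{\frac{\mathcal D(\mathcal U_F|_{\overline O})}{\abs F}: O\text{ is an $F$-marker}\Big\}\leq\mdim(X,\Gamma).$$
In a free minimal system $X_0$, every sufficiently small non-empty open set is an $F$-marker. Hence $\mdim_*(X_0\times Y,\Gamma)\leq\mdim(Y,\Gamma)$ for every system $Y$.

\begin{thm}[Szab\'o {\cite[Sections 3 and 4]{Sza}}]\label{szabo}
A free action on a space $X$ with $\dim X\leq d<\infty$ has the marker property. Moreover, $X$ has a basis of open sets whose boundaries meet each orbit in at most $d$ points.
\end{thm}

\subsection{Crossed products}
Write $A=\C(X)\rtimes\Gamma$, with $u_gfu_g^*=f\circ g^{-1}$, and let $\mathbb E:A\to\C(X)$ be the canonical faithful conditional expectation. A \emph{polynomial} is a finite sum $\sum f_gu_g$, possibly with matrix-valued coefficients. Its \emph{left support} is $\bigcup_g\supp f_g$, and its \emph{right support} is the left support of its adjoint.

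For a closed invariant set $Y$, put $A_Y=\C(Y)\rtimes\Gamma$. The quotient map $a\mapsto a|_Y$ has kernel $\C_0(X\setminus Y)\rtimes\Gamma$. We say that an open set $E$ \emph{annihilates} $b\in A$ if $fb=bf=0$ for all $f\in\C_0(E)$.

\subsection{Subequivalence of sets}
We consider subsets of $X\times\mathbb N$ which meet finitely many levels, and write $[n]=\{1,\dots,n\}$. A sum $C+C'$ or a multiple $nC$ is a disjoint union, formed after relabelling the levels. A \emph{translation} is a map of the form $(x,i)\mapsto(gx,j)$.

Following Kerr \cite{Kerr}, for $C$ compact and $U$ open we write $C\prec U$ if $C$ is a finite union of compact pieces, possibly overlapping, which have pairwise disjoint translates in $U$. The union of these translates is called the \emph{image}.

The pieces can be enlarged slightly, so a compact neighbourhood of $C$ is also $\prec U$. Such relations can be added. They can also be composed: if $C\prec U$ with image $C'$, and $C'\prec U'$, then $C\prec U'$.

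\begin{lem}\label{implement}
Let $C,E\subseteq X$ satisfy $mC\prec nE$. Then there is a polynomial contraction $v\in\M_{n\times m}(A)$, with left support in $E$, such that $v^*v$ is a diagonal matrix of functions equal to $1$ on $C$.
\end{lem}
\begin{proof}
Let the piece $C_\alpha\times\{i_\alpha\}$ be sent by $g_\alpha$ to level $j_\alpha$. Take functions $\theta_\alpha\geq0$, supported in slightly larger pieces, whose sum on each level is at most $1$ and equals $1$ on $C$. Put $v=\sum_\alpha e_{j_\alpha,i_\alpha}\otimes u_{g_\alpha}\theta_\alpha^{1/2}$.
\end{proof}

\begin{lem}\label{small-marker}
For every full open set $E$ and every $n$, there is a finite set $F\subseteq\Gamma$ such that $n\overline O\prec E$ for all $F$-markers $O$.
\end{lem}
\begin{proof}
Choose a compact set $E_0\subseteq E$ and a finite set $S$ with $S^{-1}E_0=X$. Choose $t_1,\dots,t_n$ such that the sets $St_i$ are disjoint, and let $F$ be their union. Cover the $i$th copy of $\overline O$ by the sets $\overline O\cap(st_i)^{-1}E_0$, $s\in S$, and translate them by $st_i$.
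\end{proof}

\section{Some lemmas on limits of invertible elements}

In this section $A$ is any unital C*-algebra. Let $\G=\bigcup_n\overline{\GL_n(A)}$. This set contains the positive matrices and is closed under products. For a positive contraction $\varphi\in\M_n(A)$, let $\G_\varphi$ be the set of square matrices $x$ with
$$x\oplus(1-\varphi)\in\G .$$

If $a=v\abs a$ is the polar decomposition of $a\in A$, put $a_\beta=v(\abs a-\beta)_+\in A$. By a theorem of R{\o}rdam \cite[Theorem 2.2]{Ror88},
\begin{equation}\label{rordam}
\beta>\dist(a,\GL(A))\ \Longrightarrow\ a_\beta=u\abs{a_\beta}\text{ for some unitary }u\in A .
\end{equation}

\begin{lem}\label{jacobson}
Let $R\in\M_{m\times n}(A)$ and $T\in\M_{n\times m}(A)$. If $1+TR\in\G$, then $1+RT\in\G$.
\end{lem}
\begin{proof}
Let $1+TR+y$ be invertible, with $y$ small, and put $T'=(1+y)^{-1}T$. Then $1+T'R$ is invertible. By Jacobson's lemma so is $1+RT'$, which is close to $1+RT$.
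\end{proof}

\begin{lem}\label{move}
The set $\G_\varphi\cap\M_m(A)$ is closed, contains $\overline{\GL_m(A)}$, and is closed under products. If $x\in\G$, and $r=r\varphi$ and $t=\varphi t$ are matrices of the appropriate sizes, then $x+rt\in\G_\varphi$.
\end{lem}
\begin{proof}
If $y\oplus(1-\varphi)^2\in\G$, then $y\in\G_\varphi$: multiply by $1\oplus(1-\varphi+\delta)^{-1}$ and let $\delta\to0$. This proves closure under products. The last statement follows in the same way from
$$\begin{pmatrix}1&0\\0&1-\varphi\end{pmatrix}\begin{pmatrix}1&r\\0&1\end{pmatrix}\begin{pmatrix}x&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}\begin{pmatrix}1&0\\0&1-\varphi\end{pmatrix}=\begin{pmatrix}x+rt&0\\0&(1-\varphi)^2\end{pmatrix}.$$
The remaining statements are clear.
\end{proof}

\begin{lem}\label{internal}
Let $b,e\in\M_m(A)$ satisfy $e\geq0$ and $be=eb=0$, and let $z\in\M_{m\times n}(A)$ be a contraction with $ez=z$. If $b+e\in\G_{z^*z}$, then $b\in\G$.
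\end{lem}
\begin{proof}
The element $c=b+e-1$ satisfies $cz=0$ and $z^*c=0$. By polar decomposition, $c=c'c''$ with $z^*c'=0$ and $c''z=0$. Lemma \ref{jacobson} gives $(1+c''c')\oplus(1-z^*z)\in\G$. Applying it again, with $R=(c',-z)$ and $T=\binom{c''}{z^*}$, one obtains $b+e-zz^*\in\G$. Finally, $b=\lim_j(b+e-zz^*)\abs b^{1/j}$.
\end{proof}

\begin{lem}\label{rotate}
Put $\delta_0=10^{-3}$. Let $y,w\in\M_{m\times n}(A)$ have norm at most $2$, with $\norm{y^*y-w^*w}<\delta_0$ and $\norm{y^*w}<\delta_0$. Then there is $G\in\GL_m(A)$ such that $Gy\psi=w\psi$ whenever $y^*y\psi=\psi$, and $Gb=b$ whenever $y^*b=w^*b=0$.
\end{lem}
\begin{proof}
Put $G_0=(1-yw^*)(1+wy^*)$. The squares of $yw^*$ and $wy^*$ have norm at most $4\delta_0$, so $G_0$ is invertible and $\norm{G_0^{-1}}\leq100$. If $y^*y\psi=\psi$, then
$$G_0y\psi=(w+r)\psi,\qquad r=y(y^*y-w^*w)-yw^*y .$$
Since $\norm{ry^*}\leq8\delta_0$, one may take $G=G_0-ry^*$.
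\end{proof}

\section{Comparison in cubical subshifts}\label{comparison}

Let $\Omega$ be a compact $\Gamma$-space with continuous functions $\omega_1,\dots,\omega_l:\Omega\to[0,1]$ whose translates separate points. In other words, $\Omega$ is a subshift of $([0,1]^l)^\Gamma$. Put
$$W=\{\omega_1>0\}+\dots+\{\omega_l>0\}.$$
No freeness is assumed, and $W$ need not be full.

\begin{thm}\label{comp}
If $C\subseteq\Omega\times\mathbb N$ is compact and $NC\prec NW$ for some $N\geq1$, then $C\prec c_0W$, where $c_0=252$.
\end{thm}

The first lemma is our substitute for clopen partitions.

\begin{lem}\label{cut}
For every finite open cover of $\Omega\times[n]$ there is a compact set $Y\prec W$ whose complement is a finite disjoint union of open sets, each contained in a member of the cover.
\end{lem}
\begin{proof}
There are a finite set $D\subseteq\Gamma$ and $\delta>0$ such that any subset of one level on which all the functions $\omega_i\circ g$, $g\in D$, vary by at most $\delta$ lies in a member of the cover. Choose pairwise disjoint finite sets $T_{j,g}\subseteq(0,1)$, for $j\in[n]$ and $g\in D$, each of which cuts $[0,1]$ into intervals shorter than $\delta$.

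Let $Y$ be the union of the sets $\{(x,j):\omega_i(gx)\in T_{j,g}\}$. Their translates $\omega_i^{-1}(T_{j,g})\times\{i\}$ are disjoint subsets of $W$. Partition the complement of $Y$ according to the level and to the intervals containing the numbers $\omega_i(gx)$.
\end{proof}

\begin{lem}\label{six}
Let $C,R$ be compact and $U$ open, with $6C+R\prec2U$. Then there are disjoint open sets $U',U''\subseteq U$ such that
$$C\prec U''+2W\quad\text{and}\quad4C+R\prec2(U'+4W).$$
\end{lem}
\begin{proof}
Let $C\subseteq\Omega\times[n]$. Write $2U=U\times\{1,2\}$, and let $\pi:2U\to U$ be the projection.

\emph{Step 1: a graph.} Enlarge the pieces of the six copies of $C$ to open sets, keeping all the translates disjoint. Apply Lemma \ref{cut} to the cover formed by the complement of $C$ and the intersections of six pieces, one from each copy. One obtains a compact set $Y_1\prec W$ and an open set $V$ with $C\cup\overline V\subseteq V\cup Y_1$. One also obtains injections
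$$s_1,\dots,s_6:V\to2U,$$
each given locally by one of finitely many translations. Their ranges are disjoint from each other and from the image of $R$.

Consider the graph with vertex set $V\times\{0,1\}$ in which $(x,0)$ has the half-edges $s_1(x),s_2(x),s_3(x)$, and $(x,1)$ has the half-edges $s_4(x),s_5(x),s_6(x)$. Two half-edges form an edge if they have the same image under $\pi$. Attach a new vertex, called a leaf, to every unmatched half-edge. Loops and double edges count as cycles.

For $x_0\in\Omega$, pull the graph back along $g\mapsto gx_0$, lifting each translation in the obvious way. Apart from leaves, the lifted graph has its vertices in $\Gamma\times[2n]$. The $\Gamma$-coordinates of adjacent vertices are $g$ and $\gamma g$, with $\gamma$ in a fixed finite set $D$. Choose a finite set $\Phi$ with $\abs{\Phi^{-1}\gamma\cap\Phi^{-1}}\geq\frac34\abs\Phi>0$ for all $\gamma\in D$, and put $L=2n\abs\Phi$.

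\emph{Step 2: a choice of edges far from the leaves.} In a lifted graph, let each vertex $v$ at distance more than $L+1$ from the leaves choose one of its half-edges, by the following two rules. We check that no edge is chosen from both ends.

Suppose first that $v$ lies on a cycle of length at most $L$. Direct each edge from $U\times\{1\}$ to $U\times\{2\}$, and label it by the pair of indices in $[6]^2$ of its half-edges. A cycle read from $v$ gives a non-trivial cyclically reduced word in the free group on $[6]^2$, and the first letter determines the first half-edge. Fix a bi-invariant total order on this free group. Let $w(v)$ be the largest word of a cycle of length at most $L$ read from $v$, and let $v$ choose the first half-edge of that cycle.

If $v$ and $v'$ chose the same edge in this way, with first letters $s$ and $s^{-1}$, then rotating the two cycles would give
$$s^{-1}w(v)s\leq w(v')\quad\text{and}\quad sw(v')s^{-1}\leq w(v).$$
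Hence $w(v')=s^{-1}w(v)s$. This rotation of $w(v)$ cannot begin with $s^{-1}$, a contradiction. Note also that both ends of an edge chosen by this rule lie on a cycle of length at most $L$.

Suppose next that $v$ lies on no such cycle. Consider the windows $\Phi t\times[2n]$, indexed by $t\in\Gamma$. In each component of the subgraph induced on a window, call root the first vertex for a fixed ordering of $\Phi\times[2n]$. A window has at most $L$ vertices, so every edge at $v$ in this subgraph is a bridge, and at most one of them leads towards the root. The vertex $v$ lies in $\abs\Phi$ windows. Let it choose its first half-edge which leads towards the root in at most $\frac13\abs\Phi$ of them.

The two ends of an edge share at least $\frac34\abs\Phi$ windows. If the edge is a bridge in these windows, then in each of them it leads towards the root from one end. As $\frac34>\frac23$, it is not chosen from both ends.

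Both rules are invariant under right translations and depend only on the ball of radius $L+1$. They therefore define a choice in the original graph, which is locally constant as a function of the vertex.

\emph{Step 3: extension to the remaining vertices.} Choose a continuous function $\rho:\Omega\times[n]\to[0,1]$ which equals $1$ near $Y_1$ and has $\supp\rho\prec W$. Regard $\rho$ as a function on the vertices, with value $1$ on the leaves. Put $\eps=1/(L+2)$ and, using the graph distance, define
$$Q(v)=\inf_{v'}\big(1-\rho(v')+\eps\dist(v,v')\big)\in[0,1].$$
Write $v^h$ for the other end of the half-edge $h$ at $v$. The function $Q$ is obtained from $1-\rho$ by finitely many iterations of
$$q(v)\mapsto\min\{q(v),\ \eps+\min_hq(v^h)\}.$$
If $q\geq0$ is continuous with compact support on $V\times\{0,1\}$ and vanishes on the leaves, then $v\mapsto q(v^h)$ is continuous. By induction, $Q(v)$ and $Q(v^h)$ are continuous in $v$. Also, if $Q(v)>1-\eps/2$, then $v$ is at distance more than $L+1$ from the leaves.

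Say that $v\in V\times\{0,1\}$ \emph{claims} $h$ if either
\begin{enumerate}
\item[(a)] $Q(v^h)<Q(v)-\eps/2$, or
\item[(b)] $Q(v)>1-\eps/2$ and $v$ chooses $h$ in Step 2.
\end{enumerate}
These conditions are open. No edge is claimed from both ends: if (a) holds at one end, then neither (a) nor (b) holds at the other, and Step 2 covers the remaining case. If $\rho(v)=0$, then either $Q(v)=1$ or $Q(v^h)=Q(v)-\eps$ for some $h$. So every such vertex claims a half-edge.

\emph{Step 4: an exchange.} The compact set $C_0=C\cap\{\rho=0\}\subseteq V$ is covered by the open sets on which $(x,0)$ and $(x,1)$ claim prescribed half-edges. Apply Lemma \ref{cut} to these sets and the complement of $C_0$. This gives a compact set $Y_2\prec W$ and an open set $O\subseteq V$ with $C_0\subseteq O\cup Y_2$. For $x\in O$, it also gives half-edges $\sigma(x)$ and $\sigma'(x)$, of locally constant index, claimed by $(x,0)$ and $(x,1)$ respectively. The maps $\pi\sigma$ and $\pi\sigma'$ are injective and have disjoint ranges.

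Removing a small neighbourhood of $Y_2$ from $C_0$, one obtains compact sets $C_1\subseteq O$ and $Y\prec2W$ with $C\subseteq C_1\cup Y$. Choose open sets with
$$C_1\subseteq O_1\subseteq\overline{O_1}\subseteq O_2\subseteq\overline{O_2}\subseteq O,$$
and put $U''=\pi\sigma(O_1)$ and $U'=U\setminus\pi\sigma(\overline{O_1})$. Then $C\prec U''+2W$.

The other four half-edges of the points of $C_1$ give a relation $4C_1+R\prec2U$, whose image $Z$ is disjoint from $\sigma(O)\cup\sigma'(O)$. Let $\bar\sigma(x)$ be the second point of $2U$ above $\pi\sigma(x)$. Move $Z\cap\bar\sigma(\overline{O_2})$ by $\bar\sigma(x)\mapsto\sigma'(x)$, and leave $Z\setminus\bar\sigma(O_2)$ in place. These two compact sets cover $Z$, and their images are disjoint subsets of $2U'$. Thus $4C_1+R\prec2U'$, and therefore $4C+R\prec2U'+8W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Let us first show that, for every open set $U$,
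\begin{equation}\label{halve}
NC\prec2U\ \Longrightarrow\ (\lfloor N/2\rfloor-2)_+\,C\prec U+\lfloor24\log_2N\rfloor W .
\end{equation}
This is trivial for $N\leq5$. For $N\geq6$, put $n=\lfloor N/6\rfloor$. Lemma \ref{six} gives $nC\prec U''+2W$ and $(N-2n)C\prec2(U'+4W)$. Apply the induction hypothesis to the second relation and add the first. Since $N-2n\leq\frac9{11}N$ and $24\log_2\frac{11}9>6$, this proves \eqref{halve}.

Now put $N_j=5\cdot2^j-4$, so that $N_0=1$ and $N_j/2-2=N_{j-1}$. Choose $h$ with $N_h\leq N<N_{h+1}$. Then $N_hC\prec M_hW$ with $M_h=10\cdot2^h$. By \eqref{halve}, $N_jC\prec M_jW$ for all $j\leq h$, where $M_{j-1}=\lceil M_j/2\rceil+24(j+3)$. Finally,
$$M_0\leq10+\sum_{j\geq1}2^{1-j}\big(24(j+3)+1\big)=252. \qedhere$$
\end{proof}

\section{Zero divisors of $\C(X)\rtimes\Gamma$}\label{zero}

\begin{lem}\label{petridis}
For every finite set $K\ni e$ and every $\delta>0$, there is a non-empty finite set $F\subseteq\Gamma$ such that
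$$\mu(KFB)\leq(1+\delta)\mu(FB)$$
for every invariant probability measure $\mu$ and every Borel set $B$, in any system.
\end{lem}
\begin{proof}
Among the non-empty subsets of a $(K,\delta)$-invariant set, let $F$ minimize $\abs{KF}/\abs F$. Petridis's lemma \cite[Proposition 2.1]{Pet} states that such a set satisfies $\abs{KFT}\leq\frac{\abs{KF}}{\abs F}\abs{FT}$ for all finite $T\subseteq\Gamma$. Apply this to $T=\{g\in\Phi:gx\in B\}$, with $\Phi$ finite, and integrate over $x$. One obtains
$$\abs{\{g:(KF)^{-1}g\subseteq\Phi\}}\,\mu(KFB)\leq(1+\delta)\abs{F\Phi}\,\mu(FB).$$
Now let $\Phi$ run through a F{\o}lner sequence.
\end{proof}

\begin{lem}\label{slots}
Let $C$ be a closed subset of a system $\Omega$, with $\mu(C)<\gamma$ for all invariant probability measures $\mu$. Then $NC\prec\lfloor2\gamma N+2\rfloor\Omega$ for arbitrarily large $N$.
\end{lem}
\begin{proof}
By compactness of the set of invariant measures, there is a continuous function $\theta\geq0$, equal to $1$ on $C$, with $\int\theta\,d\mu<\gamma$ for all $\mu$. Hence there are arbitrarily large finite sets $\Phi$ with $\sum_{g\in\Phi}\theta(g^{-1}y)<\gamma\abs\Phi$ for all $y\in\Omega$.

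Order $\Phi$, and put $N=\abs\Phi$ and $R_g(y)=\sum_{g'<g}\theta(g'^{-1}y)$. Cover the copy of $C$ indexed by $g$ by the sets
$$\{x\in C:\abs{R_g(gx)-j/2}\leq1/4\},\qquad0\leq j\leq2\gamma N+1/2,$$
and translate the $j$th set by $g$ to level $j$. If $y\in gC\cap g'C$ and $g'<g$, then $R_g(y)\geq R_{g'}(y)+1$. So the translates are disjoint.
\end{proof}

\begin{prop}\label{sweep}
Let $(X,\Gamma)$ have the marker property, and let $\varphi:X\to[0,1]$ be continuous and equal to $1$ on a full open set. Then every square matrix over $A$ belongs to $\G_{\varphi1_6}$.
\end{prop}
\begin{proof}
It suffices to consider $1+c$, where $c=\sum_{g\in K}f_gu_g\in\M_m(A)$ and $K=K^{-1}\ni e$ is finite. Choose a continuous function $\psi:X\to[0,1]$ with $\varphi\psi=\psi$ which equals $1$ on a full open set $E$.

\emph{Step 1: a factor.} By Lemma \ref{small-marker}, there is a full open set $O_1$ with $c_0\overline{O_1}\prec E$. Choose a finite set $S$ with $SO_1=X$, and put $\gamma=1/(4m\abs S)$. Let $F$ be given by Lemma \ref{petridis} for $\delta=\gamma/(3\abs K)$, and put $\eta=\delta/(6\abs F)$. Choose a marker $O_2$ which has at least $1/\eta$ disjoint translates and satisfies $c_0\overline{O_2}\prec E$.

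Take continuous functions $\omega_i:X\to[0,1]$ with $\{\omega_i>0\}=O_i$, such that $\omega_2=1$ on a full open set. Let $\Omega$ be the factor of $X$ which they generate, and define $W$ as in Section \ref{comparison}. Then $\Omega\prec\abs SW$, and $\mu(\{\omega_2>0\})\leq\eta$ for every invariant probability measure $\mu$ on $\Omega$.

\emph{Step 2: an exhaustion.} Write $\Omega=\bigcup_{i=1}^ns_i\{\omega_2=1\}$. Choose disjoint intervals $J_1,\dots,J_n\subseteq(0,1)$, and numbers $t_{i,j}\in J_i$ which strictly decrease in $j$. For $1\leq j\leq n$, put
$$B_j=\bigcup_{i\leq j}s_i\{\omega_2\geq t_{i,j}\},\qquad P_j=FB_j .$$
Let $P_j=\emptyset$ for $j\leq0$, and $P_j=\Omega$ for $j\geq n$. These sets are closed, and $P_j\subseteq\operatorname{int}P_{j+1}$. The set $B_{j+1}\setminus B_j$ lies in $s_{j+1}\{\omega_2>0\}\cup\bigcup_is_i\omega_2^{-1}(J_i)$. Hence $\mu(P_{j+1}\setminus P_j)\leq2\abs F\eta$. Also, $\mu(KP_j\setminus P_j)\leq\delta$ by the choice of $F$. Therefore the closed sets
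$$C_j=K\,(KP_{j+2}\setminus\operatorname{int}P_j)$$
satisfy $\mu(C_j)\leq\abs K(\delta+6\abs F\eta)<\gamma$ for all $\mu$.

By Lemma \ref{slots} and the choice of $\gamma$, one has $NmC_j\prec NW$ for some large $N$. So $mC_j\prec c_0W$ by Theorem \ref{comp}. Pulled back to $X$, this gives $mC_j\prec2E$. By Lemma \ref{implement}, there are $v_j\in\M_{2\times m}(A)$ such that $\psi v_j=v_j$ and $v_j^*v_j=1$ on $C_j$.

\emph{Step 3: a factorization.} Choose continuous functions $p_j:\Omega\to[0,1]$, $0\leq j\leq n$, with $p_j=1$ on $P_j$, $p_j=0$ outside $P_{j+1}$, and $p_0=0$. Then $p_{j+1}p_j=p_j$ and $p_n=1$. Define
$$T_j=1+p_jc,\qquad d_j=(1-p_j)c-c(1-p_j)T_j=[c,p_j]-c(1-p_j)p_jc .$$
Both $d_j$ and $(p_{j+1}-p_j)c$ have left support in $C_j$, so $v_j^*v_j$ acts on them as a left unit. Consider
$$S_j=\begin{pmatrix}T_j&0\\v_jd_j&(1-\varphi)1_2\end{pmatrix}.$$
Then $S_0=1\oplus(1-\varphi)1_2$ and $S_n=(1+c)\oplus(1-\varphi)1_2$.

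The left ideal of $\M_m(A)$ generated by $T_j$ and $d_j$ contains $(1-p_j)c$. It thus contains
$$(p_{j+1}-p_j)c=p_{j+1}(1-p_j)c\quad\text{and}\quad(1-p_{j+1})c=(1-p_{j+1})(1-p_j)c,$$
and hence also $T_{j+1}$ and $d_{j+1}$. Since $(T_j,0)=(1,0)S_j$ and $(d_j,0)=(0,v_j^*)S_j$, there is a matrix $y$ with $S_{j+1}-S_j=yS_j$.

Put $w=v_j\oplus\psi1_2$. Then $w^*w$ is a left unit for $S_{j+1}-S_j$, so
$$S_{j+1}=(1+w^*wy)S_j .$$
As $\varphi w=w$, Lemma \ref{move} gives $1+w^*wy\in\G_{\varphi1_4}$. Since $S_0\geq0$, it follows that $S_n\in\G_{\varphi1_4}$. That is, $1+c\in\G_{\varphi1_6}$.
\end{proof}

\begin{cor}\label{full-zd}
Let $(X,\Gamma)$ have the marker property, and let $E$ be a full open set. If $b\in\M_m(A)$ is annihilated on both sides by $e_{i,i}\otimes\C_0(E)$ for some $i$, then $b\in\G$.
\end{cor}
\begin{proof}
Choose a full open set $O$ with $6\overline O\prec E$, and take $\varphi$ as in Proposition \ref{sweep} with support in $O$. Let $v$ be given by Lemma \ref{implement}, and let $z\in\M_{m\times6}(A)$ have $i$th row $v\varphi^{1/2}$ and all other rows zero. Then $z^*z=\varphi1_6$, and $ez=z$ for some positive $e\in e_{i,i}\otimes\C_0(E)$. Apply Proposition \ref{sweep} and Lemma \ref{internal}.
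\end{proof}

The next lemma is an exact form of the reduction in \cite[Section 6]{LN}.

\begin{lem}\label{align}
Let the action be free, and let $e,e'\in A^+$. Suppose that some orbit meets both $\{\mathbb E(e)>0\}$ and $\{\mathbb E(e')>0\}$. Then there are $G,G'\in\GL(A)$ and a non-empty open set $E$ which annihilates $G'bG$ whenever $be=e'b=0$.
\end{lem}
\begin{proof}
After scaling, $\mathbb E(e)(x)=1$ at a point $x$ of this orbit. Approximate $e$ and $e^{1/2}$ by polynomials, and pick $t\in\Gamma$ which does not occur in the second one. Let $\theta:X\to[0,1]$ be continuous and equal to $1$ near $x$. If its support is small enough, then by freeness $y=u_t\theta$ and $w=e^{1/2}\theta$ satisfy the hypotheses of Lemma \ref{rotate}.

Hence there is an invertible $G$ with $Gf=e^{1/2}f$ for all $f\in\C(X)$ supported near $x$. Argue in the same way for $e'$, take adjoints, and translate back to $x$. This gives an invertible $G'$ with $fG'\in A(e')^{1/2}$ for all $f$ supported near $x$.
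\end{proof}

\section{Stable rank and mean dimension}

\begin{thm}\label{upper}
If $(X,\Gamma)$ has the marker property, then $\tsr(A)\leq\lfloor\frac12\mdim_*(X,\Gamma)\rfloor+2$.
\end{thm}
\begin{proof}
Let $k$ be an integer with $\mdim_*(X,\Gamma)<2(k-1)$; in particular, $k\geq2$. We must show that $\tsr(A)\leq k$. Fix $\eps>0$ and a column $a=\sum_{g\in K}f_gu_g\in A^k$, where $K=K^{-1}\ni e$. Let $\mathcal U$ be a finite open cover on whose members each $f_g$ varies by less than $\eps/\abs K$.

For a finite set $F$ and $t\in F$, put $F^\circ=\{h\in F:Kh\subseteq F\}\setminus\{t\}$. By the definition of $\mdim_*$, one can choose $F$, $t$, and an $F$-marker $O$ such that
$$p:=\mathcal D(\mathcal U_F|_{\overline O})<2(k\abs{F^\circ}-\abs F).$$
For $x\in\overline O$, let $M(x):\mathbb C^F\to(\mathbb C^k)^{F^\circ}$ be the matrix with entries $M(x)_{h,h'}=f_{hh'^{-1}}(hx)$. A partition of unity gives a finite complex $P$ of dimension $p$, a continuous map $q:\overline O\to P$, and a continuous matrix function $M'$ on $P$ with $\norm{M'\circ q-M}<\eps$.

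The non-injective matrices form a finite union of submanifolds of real codimension greater than $p$. So one may assume that $M'$ is everywhere injective. The orthogonal complement of its range is then a vector bundle of real rank greater than $p$, and it has a unit section. This yields a continuous field of unit vectors $\xi=(\xi_h)_{h\in F^\circ}$ on $\overline O$ with $\norm{M^*\xi}<\eps$.

Let $\theta:X\to[0,1]$ be continuous, supported in $O$, and equal to $1$ on a full open set $E$. With $e_2$ the second standard basis vector, consider the columns
$$w=\sum_{h\in F^\circ}u_h\xi_h\theta\quad\text{and}\quad y=e_2\otimes u_t\theta$$
in $A^k$. Since $O$ is an $F$-marker, $w^*w=y^*y=\theta^2$ and $y^*w=0$. For the same reason, $a^*w=\sum_{h\in F}u_h(M^*\xi)_h\theta$ has norm at most $\eps$.

Let $b\in\M_k(A)$ have first column $(1-ww^*)a$ and all other columns zero. Then $by=0$, and $fw^*b=0$ for $f\in\C_0(E)$. By Lemma \ref{rotate}, there is an invertible $G$ with $Gyf=wf$ for all such $f$. Hence $G^*b$ is annihilated on both sides by $y\,\C_0(E)y^*=e_{2,2}\otimes\C_0(tE)$.

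By Corollary \ref{full-zd}, $b$ is a limit of invertible matrices. Its first column is therefore a limit of left invertible columns, and it lies within $\eps$ of $a$.
\end{proof}

\begin{cor}\label{K1}
If the action is free and $\dim X<\infty$, then $\tsr(A)\leq2$, and the map $\GL(A)/\GL_0(A)\to\K_1(A)$ is an isomorphism.
\end{cor}
\begin{proof}
The first statement follows from Theorems \ref{szabo} and \ref{upper}. It applies also to $\C([0,1])\otimes A$ and $\C([0,1]\times\mathbb T)\otimes A$. The connected stable rank of a unital C*-algebra $B$ is at most $\tsr(\C([0,1])\otimes B)$ \cite[Lemma 2.4]{Nis}. So $A$ and $\C(\mathbb T)\otimes A$ have connected, and hence general, stable rank at most $2$. By \cite[Theorem 2.9]{Rie87}, this implies the second statement.
\end{proof}

\begin{thm}\label{sharp}
For all integers $k,h\geq2$, the group $\Gamma$ has a free action with the marker property such that
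$$\mdim(X,\Gamma)\leq2(k-1)+\frac2h\quad\text{and}\quad\tsr(A)=k+1 .$$
It also has such an action with mean dimension zero and stable rank $2$.
\end{thm}
\begin{proof}
Let $X_0$ be a Cantor set with a free $\Gamma$-action \cite{HM}, and let $\mathbb D$ be the closed unit disc.

For the last statement, take $X_0\times\mathbb D$, with the trivial action on $\mathbb D$. An element close to the coordinate function restricts on $\partial\mathbb D$ to a loop in $\GL(\C(X_0)\rtimes\Gamma)$ whose winding number with respect to a tracial state is $1$. This loop is not contractible, so the element is not invertible.

For the first statement, fix $F_0\ni e$ with $\abs{F_0}=h$ and a clopen $F_0$-marker $P\subseteq X_0$. Define
$$X=\{(x,z)\in X_0\times(\mathbb D^k)^\Gamma: z(g)_k=0\text{ whenever }gx\notin P\},$$
with the action $g(x,z)=(gx,z(\,\cdot\,g))$. This is an extension of $X_0$, so it is free and has the marker property. The projection of $X$ to $X_0\times(\mathbb D^k)^F$ has dimension at most $2(k-1)\abs F+2\abs{F_0F}/h$. This gives the bound for the mean dimension, and $\tsr(A)\leq k+1$ by Theorem \ref{upper}.

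Choose a locally constant map $\gamma:X_0\to\Gamma$ with $\gamma(x)x\in P$ for all $x$, and $\gamma=e$ on $P$. The fibres of $x\mapsto\gamma(x)x$ partition each orbit into finite tiles, each of which contains one point of $P$, its base. With $\zeta(x,z)=z(e)$, put
$$a=e_k\otimes1_{X_0\setminus P}+\sum_g\zeta\,1_{\{\gamma=g^{-1}\}}u_g\in A^k .$$
Let $\pi_{(x,z)}$ be the regular representation on $\ell^2(\Gamma)$ at the point $(x,z)$. The operator $\pi_{(x,z)}(a)$ sends $\delta_g$ to $\delta_g\otimes e_k$ if $g$ is not a base. It sends the basis vector at the base of a tile $T$ to $z_T=\sum_{g\in T}\delta_g\otimes z(g)$.

Let $b\in A^k$ be left invertible, and put $q=1-b(b^*b)^{-1}b^*$. Then $\norm{a^*q}\leq\norm{a-b}$. The projection $q$ has trace $k-1>0$ for the trace given by an invariant measure on $X_0\times\{0\}$. So $\pi_{(x,0)}(q)\neq0$ for some $x$.

Fix this $x$, and consider the compact convex set $B=\{z:(x,z)\in X\}$. The maps $z\mapsto tz$, $0\leq t\leq1$, induce a continuous path of endomorphisms of $A$. Hence the projections $z\mapsto\pi_{(x,tz)}(q)$ form a norm continuous path of adjointable operators on the Hilbert $\C(B)$-module $\C(B,\ell^2(\Gamma)^k)$. They are unitarily equivalent, so there is a continuous field of unit vectors $v(z)$ in the range of $\pi_{(x,z)}(q)$.

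Let $v_T(z)$ be the component of $v(z)$ along the coordinates over $T$ in which $z_T$ is allowed to be non-zero. Choose $\delta_T>0$ with $\sum_T\delta_T^2\leq\frac12$. By the Schauder--Tychonoff theorem, there is $z\in B$ with
$$z_T=\frac{v_T(z)}{\max\{\norm{v_T(z)},\delta_T\}}\quad\text{for every tile }T .$$
Then $\abs{\langle z_T,v_T(z)\rangle}^2\geq\norm{v_T(z)}^2-\delta_T^2$. The other coordinates of $v(z)$ appear unchanged in $\pi_{(x,z)}(a)^*v(z)$. Therefore
$$\norm{a-b}^2\geq\norm{\pi_{(x,z)}(a)^*v(z)}^2\geq\tfrac12,$$
and $\tsr(A)>k$.
\end{proof}

\section{Stable rank one for free actions on finite-dimensional spaces}

In this section the action is free and $\dim X\leq d$, where $1\leq d<\infty$. Put
$$n_1=\lfloor d/2\rfloor+2,\qquad n_2=c_0(2d+2),\qquad n=n_1+2n_2,\qquad s=(d+2)n+9d .$$
Let $K=K^{-1}\ni e$ be finite. The \emph{$K$-components} of a set $O\subseteq X$ are the components of the graph which joins $x\in O$ to $gx\in O$ for $g\in K$. Call $O$ \emph{$K$-bounded} if their cardinalities are bounded.

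\begin{lem}\label{carve}
Let $L\subseteq V\subseteq X$, with $L$ compact and $V$ open, and let $m\geq1$. Then there are an open set $V_0$ with $L\subseteq V_0\subseteq V$ and a compact set $Y$ such that $V_0\setminus Y$ is $K$-bounded and $mY\prec n_2V$.
\end{lem}
\begin{proof}
Let $\mathfrak B$ be the invariant Boolean algebra of sets whose boundary meets the orbits in a bounded number of points. Put $\delta=1/(3m)$, and choose a non-empty finite set $\Phi$ with $\abs{K\Phi\setminus\Phi}\leq\frac\delta2\abs\Phi$. By Theorem \ref{szabo}, there is an open set $V_0\in\mathfrak B$ between $L$ and $V$. There is also a partition of $X$ into sets $X_1,\dots,X_l\in\mathfrak B$, each of which has disjoint $K\Phi$-translates.

We use a greedy procedure of Ornstein--Weiss type, starting from $R=V_0$ and $Y_0=\emptyset$. Call a point $x$ \emph{good} if
$$\Phi x\cap R\neq\emptyset\quad\text{and}\quad\abs{(K\Phi\setminus\Phi)x\cap R}\leq\delta\abs{\Phi x\cap R}.$$
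A round consists of $l$ steps. At step $i$, for all currently good $x\in X_i$, add $(K\Phi\setminus\Phi)x\cap R$ to $Y_0$ and delete $K\Phi x$ from $R$. Perform $J$ rounds, where $(1-\frac1{2\abs\Phi})^J\leq\delta$, and then add what is left of $R$ to $Y_0$. Then $Y_0\in\mathfrak B$, and each $K$-component of $V_0\setminus Y_0$ lies in a set $\Phi x$.

Let $\lambda:\mathfrak B\to[0,\infty]$ be invariant and finitely additive, with $\lambda(V_0)=1$. The sets added to $Y_0$ during the rounds have total measure at most $\delta$. At the start of a round, $\int\abs{\Phi x\cap R}\,d\lambda=\abs\Phi\lambda(R)$. The points which are not good contribute at most $\delta^{-1}\abs{K\Phi\setminus\Phi}\lambda(R)\leq\frac12\abs\Phi\lambda(R)$ to this integral. So the good points have measure at least $\frac12\lambda(R)$.

For each such point $x$, some point of $\Phi x\cap R$ is deleted during the round: if none is deleted before the turn of $x$, then $x$ is still good at its turn. Thus the round decreases $\lambda(R)$ by at least $\lambda(R)/(2\abs\Phi)$. It follows that $m\lambda(Y_0)\leq2m\delta<1$.

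In a positively ordered abelian semigroup, if $x$ is dominated by a multiple of $y$, and $\lambda(x)<1$ for all states with $\lambda(y)=1$, then $(N+1)x\leq Ny$ for some $N$ \cite[Proposition 2.1]{OPR}. Apply this to the type semigroup of $\mathfrak B$. For some $N$, the set $NmY_0$ has a finite partition into members of $\mathfrak B$ with disjoint translates in $NV_0$.

The union of the boundaries of these pieces is compact, and it meets each orbit in at most $r$ points, for some $r$. Put $\ell=(r+1)(\abs\Phi+1)$. By compactness, this union has an open neighbourhood $\Delta$ which meets each set $K^\ell x$ in at most $r$ points. Put $Y=Y_0\setminus\Delta$. The pieces become compact when $\Delta$ is removed, so $Y$ is compact and $NmY\prec NV$. A simple $K$-path in $V_0\setminus Y$ with $\ell$ vertices would contain $r+1$ points of $\Delta$. Hence $V_0\setminus Y$ is $K$-bounded.

Finally, take an embedding $\iota:X\to[0,1]^{2d+1}$ and a continuous function $\theta:X\to[0,1]$ with $\{\theta>0\}=V$. Let $\Omega$ be the factor generated by $\theta,\theta\iota_1,\dots,\theta\iota_{2d+1}$. The factor map identifies $\Gamma V$ with an open subset of $\Omega$, and under this identification $V\subseteq W\subseteq(2d+2)V$. Theorem \ref{comp} gives $mY\prec n_2V$.
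\end{proof}

\begin{lem}\label{block}
Let $O$ be open and $K$-bounded, and let $D$ be the C*-algebra generated by the sets $\C_0(O\cap gO)u_g$, $g\in K$. If $\varphi:X\to[0,1]$ is continuous and equal to $1$ on $O$, then $1+\M_m(D)\subseteq\G_{\varphi1_{n_1}}$ for all $m$.
\end{lem}
\begin{proof}
The algebra $D$ is the C*-algebra of the open subgroupoid whose classes are the $K$-components of $O$. Filter $O$ by the open sets on which these components have at least $r$ points. Filter each stratum further by the saturations of finitely many open sets which cover $X$ and meet each component at most once. This gives a finite composition series of $D$ whose subquotients have the form $\M_r(\C_0(Z))$, with $Z\subseteq X$ locally closed. These have stable rank at most $\lfloor d/2\rfloor+1$. Since $\tsr(B)\leq\max\{\tsr(I),\tsr(B/I)+1\}$ for every extension \cite[Section 4]{Rie83}, the algebra $D^+$ obtained by adjoining a new unit has stable rank at most $n_1$.

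Consequently, every $(m+n_1)\times m$ matrix over $D^+$ can be approximated by the first $m$ columns of an invertible matrix. Indeed, approximate the first column by a left invertible one. As the Bass stable rank is at most $n_1$, an invertible matrix carries this column to the first basis vector. Now use induction on $m$.

Let $c\in\M_m(D)$, and let $G$ be invertible over $D^+$, with first $m$ columns close to $\binom{1+c}0$. After multiplying on the left by a scalar matrix close to $1$, the scalar part $\Lambda$ of $G$ has first columns $\binom10$. Replacing $G$ by $G\Lambda^{-1}$, one may assume that $G-1$ has entries in $D$. Since $D(1-\varphi)=0$, the element $G(1\oplus(1-\varphi)1_{n_1})$ of $\G$ is close to $(1+c)\oplus(1-\varphi)1_{n_1}$.
\end{proof}

The following is a version of Proposition \ref{sweep} for open sets which need not be full.

\begin{prop}\label{relative}
Let $V$ be open, and let $\varphi:X\to[0,1]$ be continuous and equal to $1$ on $V$. Then $1+c\in\G_{\varphi1_n}$ for every $c\in\C_0(\Gamma V)\rtimes\Gamma$.
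\end{prop}
\begin{proof}
One may assume that $c$ is a polynomial whose right support is a compact subset of $\Gamma V$. Choose finitely many positive functions $\theta_g\in\C_c(gV)$ with sum $1$ on that support, and let $T$ be the column $(u_g^*\theta_g^{1/2})_g$. Then $c=(cT^*)T$. By Lemma \ref{jacobson}, one may replace $c$ by $TcT^*$. So let $c=\sum_{g\in K}f_gu_g\in\M_m(A)$ have left and right supports in a compact set $L\subseteq V$.

Take $V_0$ and $Y$ from Lemma \ref{carve}. Choose a continuous function $\chi:X\to[0,1]$, equal to $1$ near $Y$, with $m\supp\chi\prec n_2V$, and put $c_1=(1-\chi)c(1-\chi)$. By Lemma \ref{block}, applied to $O=V_0\setminus Y$, one has $(1+c_1)\oplus(1-\varphi)1_{n_1}\in\G$.

Lemma \ref{implement} gives $v=\varphi v\in\M_{n_2\times m}(A)$ with $v^*v\chi=\chi$. Then
$$c-c_1=\begin{pmatrix}v^*&(1-\chi)c\chi v^*\end{pmatrix}\begin{pmatrix}v\chi c\\v\end{pmatrix},$$
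and Lemma \ref{move} completes the proof.
\end{proof}

One more lemma is needed to deal with the boundary of $V$.

\begin{lem}\label{boundary}
Let $\Delta$ be a compact set which meets each orbit in at most $d$ points, and let $t_1\Delta,\dots,t_s\Delta$ be disjoint subsets of an open set $E$. Suppose that $E$ annihilates $b\in\overline{\GL(A)}$, and let $\eps>0$. Then $\Delta$ has an open neighbourhood $U$ such that $b_\eps+e\in\G$ for every positive $e\in\C_0(t_1U\cup\dots\cup t_nU)$.
\end{lem}
\begin{proof}
By \eqref{rordam}, $b_\eps=u\abs{b_\eps}$ for a unitary $u$. Consider the rows $z=(u_{t_1},\dots,u_{t_n})$ and $z'=(u_{t_{n+1}},\dots,u_{t_s})$, and approximate $z'^*uz$ within $\delta_0/2$ by a polynomial $\sum_{g\in K}f_gu_g$. Choose a continuous function $\theta:X\to[0,1]$, equal to $1$ on an open set $U\supseteq\Delta$. Take its support so small that the sets $t_j\supp\theta$ are disjoint subsets of $E$, and that each set $Kx$ meets $\supp\theta$ in at most $d$ points.

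The matrix $M(x)=\big(f_g(x)\theta(g^{-1}x)\big)_{g\in K}$ has $s-n$ rows and rank at most $dn$. So, for any $\delta>0$, the matrix function $(\delta-MM^*)_+$ has rank at least $n+9d$ everywhere. Over a space of dimension at most $d$, a pointwise rank gap of $9d$ implies Cuntz subequivalence \cite[Theorem 3.15]{Toms}. Hence there is an isometry $\xi\in\M_{(s-n)\times n}(\C(X))$ with $\norm{\xi^*M}^2\leq\delta$. For small $\delta$, this gives $\norm{\xi^*z'^*uz\theta}<\delta_0$.

Put $y_0=z\theta$, $y_1=z'\theta\xi$ and $y_2=uz\theta$. Then
$$y_i^*y_i=\theta^21_n,\qquad y_i^*b_\eps=0,\qquad y_1^*y_0=0,\qquad\norm{y_1^*y_2}<\delta_0 .$$
Two applications of Lemma \ref{rotate} give an invertible $G$ with $Gb_\eps=b_\eps$ and $Guzf=zf$ for all $f\in\C_0(U)$. Then $b_\eps+e=Gu(\abs{b_\eps}+e)\in\G$.
\end{proof}

\begin{thm}\label{criterion}
Let the action be free, with $\dim X<\infty$. Then $\tsr(A)=1$ if, and only if, for every non-empty closed invariant set $Y$, the algebra $A_Y$ is finite and $\K_1(A)\to\K_1(A_Y)$ is surjective. Otherwise $\tsr(A)=2$.
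\end{thm}
\begin{proof}
By Corollary \ref{K1}, $\tsr(A)\leq2$. If $\tsr(A)=1$, then every quotient has stable rank one, and so it is finite. Moreover, an invertible matrix over a quotient is close to the image of an invertible matrix over $A$. Thus the conditions are necessary.

Assume that the conditions hold. They pass to closed invariant subsets. By Corollary \ref{K1}, every invertible element of $A_Y$ lifts to an invertible element of $A$. Suppose that $\alpha=\dist(a,\GL(A))>0$ for some $a\in A$.

\emph{Step 1: a minimal counterexample.} Consider the non-empty closed invariant sets $Y$ with $\dist(a|_Y,\GL(A_Y))=\alpha$. The intersection of a chain of such sets is again one, because its crossed product is the inductive limit of theirs. By Zorn's lemma, one may assume that
\begin{equation}\label{minimal}
\dist(a|_Y,\GL(A_Y))<\alpha\quad\text{for every closed invariant set }Y\neq X .
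\end{equation}

Put $p=(\frac\alpha2-\abs a)_+$ and $p'=(\frac\alpha2-\abs{a^*})_+$. Since $A$ is finite and $a$ is not invertible, $p\neq0$. If $p'|_Y=0$, then $a|_Y$ is invertible by finiteness. In that case $\abs a$ and $\abs{a^*}$ are unitarily equivalent in $A_Y$, and so $p|_Y=0$. Since $\mathbb E$ is faithful, taking for $Y$ an orbit closure shows that every orbit which meets $\{\mathbb E(p)>0\}$ also meets $\{\mathbb E(p')>0\}$. By Lemma \ref{align}, there are invertible elements $G,G'$ and a non-empty open set $E$ which annihilates $G'a_\beta G$ for all $\beta\geq\alpha/2$.

\emph{Step 2: an ideal.} Choose a non-empty open set $V$ according to the following two cases.
\begin{enumerate}
\item[(i)] Some orbit meets $E$ in at least $s$ points. By Theorem \ref{szabo}, one can take $V$ such that $\overline V$ has disjoint translates $t_1\overline V,\dots,t_s\overline V$ in $E$, and $\partial V$ meets each orbit in at most $d$ points.
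\item[(ii)] Every orbit meets $E$ in fewer than $s$ points. Take $x\in E$ whose orbit meets $E$ in the largest number of points. A small neighbourhood $V$ of $x$ then meets each orbit at most once.
\end{enumerate}
Put $Y=X\setminus\Gamma V$ and $I=\C_0(\Gamma V)\rtimes\Gamma$. By \eqref{minimal} and \eqref{rordam}, there is $\beta\in[\alpha/2,\alpha)$ such that $b=G'a_\beta G$ satisfies $b|_Y\in\overline{\GL(A_Y)}$. (If $Y=\emptyset$, the conditions on $Y$ here and below are vacuous.) Since $\norm{a-a_\beta}<\alpha$, one has $b\notin\G$. We shall contradict this. As invertible elements lift,
\begin{equation}\label{lift}
x\in A,\ \ x|_Y\in\overline{\GL(A_Y)}\ \Longrightarrow\ x\in\overline{\GL(A)(1+I)} .
\end{equation}

\emph{Step 3: case (i).} Let $\eps>0$. Apply Lemma \ref{boundary} to the system $Y$, with $\Delta=\overline V\cap Y\subseteq\partial V$, to obtain a relatively open set $U\subseteq Y$. Choose continuous functions $\varphi,\varphi':X\to[0,1]$ with $\varphi=1$ on $V$ and $\varphi'\varphi=\varphi$, such that $Y\cap\supp\varphi'\subseteq U$ and the sets $t_j\supp\varphi'$ are disjoint subsets of $E$. Put
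$$e=\sum_{j=1}^nu_{t_j}\varphi'u_{t_j}^*,\qquad z=(u_{t_1}\varphi^{1/2},\dots,u_{t_n}\varphi^{1/2}).$$
Then $(b_\eps+e)|_Y\in\overline{\GL(A_Y)}$. By \eqref{lift}, Proposition \ref{relative} and Lemma \ref{move}, $b_\eps+e\in\G_{\varphi1_n}$. Since $ez=z$ and $z^*z=\varphi1_n$, Lemma \ref{internal} gives $b_\eps\in\G$. Letting $\eps\to0$, one obtains $b\in\G$.

\emph{Step 4: case (ii).} Here $I\cong\C_0(V)\otimes\mathcal K$. Let $Z\subseteq V$ be compact, and let $J\subseteq I$ be the ideal corresponding to $V\setminus Z$. By the hypothesis on $\K_1$, the map $\K_0(J)\to\K_0(A)$ is injective. Hence so is $\K_0(J)\to\K_0(I)$, and $\K^1(V)\to\K^1(Z)$ is surjective.

Taking determinants and using homotopy extension, one sees that every continuous map $Z\to\mathbb T$ extends to $V$. Therefore all compact subsets of $V$ have dimension at most one, and so does the one-point compactification of $V$. It follows that $\tsr(I)=1$, and \eqref{lift} gives $b\in\G$.

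In both cases $b\in\G$, which is the desired contradiction.
\end{proof}

\section{Two remarks}\label{remarks}

\subsection{Minimal actions}
The stable rank theorem of \cite{LN} follows from Section \ref{zero} alone. Let the action be free and minimal, with $X$ of any dimension, and let $a\in A$ be non-invertible. The algebra $A$ has a faithful trace, so it is finite. Hence $(\beta-\abs a)_+$ and $(\beta-\abs{a^*})_+$ are non-zero for all $\beta>0$. Every non-empty open set is full, so Lemma \ref{align} and Corollary \ref{full-zd} give $a_\beta\in\G$. Thus $\tsr(A)=1$.

\subsection{Remaining cases}
Two questions are not settled here. First, if $\mdim(X,\Gamma)$ is a positive even integer, we do not know whether the bound in Theorem A can be lowered by one. Second, the conditions of Theorem B are necessary in any dimension, but we do not know whether they are sufficient for all free actions with the marker property.

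\end{document}
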